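\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsthm,mathtools,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\sM}{\mathsf M}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sE}{\mathsf E}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle#1\rangle}

\begin{document}
\title[Multi-solitons for the Skyrme model]{Multi-solitons with prescribed
radiation for the Skyrme model without symmetry}
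\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Skyrme model on $\R^{1+3}$, a quasilinear wave system, with no
symmetry assumption. We prove that any finite family of Skyrmions and
anti-Skyrmions with distinct velocities, together with any free wave with smooth
compactly supported data, is the asymptotic state of a smooth solution. The
speeds, directions, positions and orientations of the solitons are otherwise
arbitrary, and the radiation may be large. The construction rests on chiral
symmetry, by which a Skyrmion responds to the gradient of the surrounding field
but not to its value.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The classical Skyrme model}
In Skyrme's theory \cite{Skyrme61,Skyrme62}, baryons are solitons of a pion field
$\Psi:\R^{1+3}\to\bS^3$. We regard $\bS^3$ as the unit quaternions and $\R^3$ as
the imaginary quaternions, so that $[a,b]=2a\times b$. With the metric
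$\operatorname{diag}(-1,1,1,1)$ and $A=\Psi^{-1}d\Psi$, the Lagrangian is
\[
 \mathcal L(A)=\tfrac12A_\alpha\cdot A^\alpha
 +\tfrac14(A_\alpha\times A_\beta)\cdot(A^\alpha\times A^\beta).
\]
Its Euler--Lagrange equation is
\begin{equation}\label{eq:skyrme}
 \cN(\Psi)\coloneqq\rd_\alpha J^\alpha(A)=0,\qquad
 J^\alpha(A)\coloneqq\frac{\rd\mathcal L}{\rd A_\alpha}
 =A^\alpha+A_\beta\times(A^\alpha\times A^\beta).
\end{equation}
We impose $\Psi\to1$ at spatial infinity. The degree of $\Psi(t)$ is then the
baryon number. Near the vacuum, \eqref{eq:skyrme} linearizes to the wave equation
$\Box\phi=0$ for $\phi:\R^{1+3}\to\R^3$, where $\Box=-\rd_t^2+\Delta$.

\subsection{Moving Skyrmions}
The \emph{Skyrmion} is the static solution of degree one given by
\[
 U(y)=-\cos Q(r)-\frac yr\sin Q(r),\qquad r=|y|,
\]
where $Q$ is the unique solution \cite{KL83,MT91} of
\begin{equation}\label{eq:ode}
 (r^2+2\sin^2Q)Q''+2rQ'+\sin(2Q)\Big((Q')^2-1-\frac{\sin^2Q}{r^2}\Big)=0
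\end{equation}
with $Q(0)=0$ and $Q(\infty)=\pi$. Let $(s_j,y_j)\in\R\times\R^3$ be coordinates
obtained from $(t,x)$ by a Poincar\'e transformation that preserves the direction
of time. We call the solution
\[
 U_j(t,x)=U(y_j(t,x))
\]
a \emph{moving Skyrmion}. It is a function of $x-v_jt$, where $|v_j|<1$ is its
velocity. The choice of coordinates also encodes its position and orientation.
Spatial reflections are allowed, and they produce anti-Skyrmions, of degree $-1$.

\subsection{Main results}
Jeong \cite{Jeong26} recently determined the long-time dynamics in the
corotational class, where \eqref{eq:skyrme} can be transformed into a scalar
semilinear equation: each finite-energy solution splits into one static solution
and a free wave. Corotational symmetry fixes the soliton at the origin, so that
setting excludes the configurations of several separate baryons for which the
model was designed. Without symmetry, the asymptotic states suggested by the
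soliton resolution conjecture are sums of moving Skyrmions and a free wave. Our
aim is to show that these states occur.

We first record the spectral input. Let $E$ be the static energy, and define its
Hessian $\cH$ at $U$ by
$\jp{\cH\eta,\eta}=\frac{d^2}{d\eps^2}E(Ue^{\eps\eta})|_{\eps=0}$. For
$\sigma=(\varpi,b)\in\R^3\times\R^3$, put
\[
 U^\sigma(y)=e^{\varpi}U(y-b)e^{-\varpi},\qquad
 \Xi_i=U^{-1}\rd_{\sigma_i}U^\sigma|_{\sigma=0},\quad 1\le i\le6.
\]
Fix $Z_i\in C_c^\infty(\R^3;\R^3)$ with $\jp{\Xi_i,Z_k}=\delta_{ik}$.

\begin{prop}[Nondegeneracy]\label{prop:nondeg}
The form $\jp{\cH\eta,\eta}$ is nonnegative on $\dot H^1(\R^3;\R^3)$, and its kernel
is spanned by $\Xi_1,\dots,\Xi_6$. If $\jp{\eta,Z_i}=0$ for all $i$, then
$\jp{\cH\eta,\eta}\gtrsim\|\nabla\eta\|_2^2$.
\end{prop}

Our main result is the following.

\begin{thm}[Multi-solitons with prescribed radiation]\label{thm:main}
Let $N\ge0$, and let $U_1,\dots,U_N$ be moving Skyrmions of degrees $\pm1$ with
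pairwise distinct velocities. Let $\phi:\R^{1+3}\to\R^3$ solve $\Box\phi=0$ with
smooth compactly supported data. Then there are $T>0$ and a smooth solution
$\Psi:[T,\infty)\times\R^3\to\bS^3$ of \eqref{eq:skyrme} such that
\begin{equation}\label{eq:decomp}
 \Psi=1+\sum_{j=1}^N(U_j-1)+\phi+\mathcal E,
\end{equation}
where, for every spacetime multi-index $\beta\ne0$,
\begin{equation}\label{eq:rate}
 \|\mathcal E(t)\|_{L^6(\R^3)}+\|\rd^\beta\mathcal E(t)\|_{L^2(\R^3)}
 \le C_\beta t^{-1}\qquad\text{for }t\ge T.
\end{equation}
\end{thm}

\begin{rem}[Consequences]
For each choice of solitons, the final-state problem is thus solvable for a dense
set of finite-energy free waves. Taking $\phi=0$ gives pure multi-solitons. Since
Skyrmion--anti-Skyrmion pairs can be added freely, every topological sector
contains solutions with arbitrarily many solitons. In particular, the one-soliton
conclusion of \cite{Jeong26} extends to no sector once symmetry is dropped.
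Reversing time gives solutions with prescribed incoming Skyrmions and radiation.
\end{rem}

\subsection{Discussion of the results}
\begin{rem}[Method and novelty]
There are three difficulties. The system is quasilinear, and its principal part is
far from $\Box$ inside each soliton. The tail $U-1$ decays only like $r^{-2}$, and
an error of size $t^{-2}$ cannot be integrated twice along the zero modes. Finally,
$Q$ is not explicit, and the linearized operator is a coupled system.

We represent all corrections by multiplication in $\bS^3$. The linearized operator
then has no zeroth-order term, which reflects the invariance under
$\Psi\mapsto g\Psi h$ for constant $g,h\in\bS^3$. As a result the initial error is
$O(t^{-3})$, and corrections passed from one soliton to another gain decay.
Nondegeneracy follows from an identity for the Hessian and a maximum principle for
the radial stress, with no computer assistance.
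\end{rem}

\begin{rem}[Multi-solitons]
Constructing multi-solitons by uniform backward estimates goes back to Merle
\cite{Merle90} and Martel \cite{Martel05}. Approximate solutions of high order were
used for long-range interactions by Krieger, Martel and Rapha\"el \cite{KMR09}, and
for the quasilinear water-wave system, with exponentially localized solitons on a
line, by Ming, Rousset and Tzvetkov \cite{MRT15}. For the semilinear energy-critical
wave equation, Martel and Merle treated dimension five \cite{MM16,MM25}, and Kadar
treated dimension three, together with a supercritical model
\cite{Kadar24a,Kadar24b}.

These last works are the closest to ours, and we use two of their ideas. One is an
energy built on a velocity field that follows each soliton \cite{MM16,MM25}. The
other is the alternation between an elliptic problem near the solitons and a wave
problem between them \cite{Kadar24a,Kadar24b}, which Kadar traces to the gluing
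methods of Hintz.
\end{rem}

\begin{rem}[Related work]
The product of Skyrmions was proposed as an approximation in \cite{Skyrme62}. Static
interactions are analyzed in \cite{MSS04}, and numerical work on collisions is
surveyed in \cite{MS04}. We know of no earlier construction of solutions of
\eqref{eq:skyrme} with several receding solitons. Creek, Donninger, Schlag and
Snelson \cite{CDSS17} proved linear stability of $U$ under corotational
perturbations. In that class, positivity of the Hessian is also related to the
convexity found in \cite{Jeong26}. General perturbations have been studied
numerically; see \cite{GH18}. Hyperbolicity of \eqref{eq:skyrme} near static fields
is due to Wong \cite{Wong11}.
\end{rem}

\begin{rem}[What is not proved]
Theorem~\ref{thm:main} is the existence half of the resolution picture. We do not
prove that general solutions decompose as in \eqref{eq:decomp}; indeed
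\eqref{eq:skyrme} need not even be hyperbolic for large data \cite{CB94,Wong11}. We
also do not address uniqueness or forward stability of our solutions, their
behavior for $t<T$, or equal velocities.
\end{rem}

\subsection{Notation}
We write $\rd$ for spacetime derivatives and $\nabla$ for spatial ones. The norm
$\|\cdot\|_p$ and the pairing $\jp{\cdot,\cdot}$ are those of $L^p(\R^3)$ and
$L^2(\R^3)$, and $\jp y=(1+|y|^2)^{1/2}$. Implicit constants may depend on $U_j$,
$\phi$ and the number of derivatives. The smooth cutoff $0\le\chi\le1$ equals $1$
on $[0,1]$ and $0$ on $[2,\infty)$.

Let $C^{\alpha\beta}(A)=\rd J^\alpha/\rd A_\beta$. These are $3\times3$ matrices
with $(C^{\alpha\beta})^T=C^{\beta\alpha}$. If $h$ is $\bS^3$-valued and
$m=dh\,h^{-1}$, then $(\Psi h)^{-1}d(\Psi h)=h^{-1}(A+m)h$, and hence
\begin{equation}\label{eq:gauge}
 h\,\cN(\Psi h)\,h^{-1}=\rd_\alpha J^\alpha(A+m)+[J^\alpha(A+m),m_\alpha].
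\end{equation}
For $h=e^\eta$, the part of the right-hand side that is linear in $\eta$ is
\begin{equation}\label{eq:P}
 P_\Psi\eta=\rd_\alpha\big(C^{\alpha\beta}(A)\rd_\beta\eta\big)
 +[J^\alpha(A),\rd_\alpha\eta].
\end{equation}
In particular $P_1=\Box$. In rest coordinates $(s,y)$,
\begin{equation}\label{eq:PU}
 P_U=-M\rd_s^2-\cH,\qquad M=-C^{00}\ge I,\qquad
 \cH\eta=-\rd_i(C^{ik}\rd_k\eta)-[J^i,\rd_i\eta].
\end{equation}
We denote by $S^q(\R^d)$ the smooth functions with
$|\rd^\beta f|\les\jp{\cdot}^{-q-|\beta|}$ for all $\beta$.

\subsection{Outline of the proof}
\mbox{}

\smallskip\noindent\emph{1. Nondegeneracy.}
In Section~\ref{sec:static} we express the Hessian through quantities that vanish
on infinitesimal rigid motions, and we expand in spherical harmonics. Positivity
in each mode reduces to pointwise bounds on the radial stress of $U$.

\smallskip\noindent\emph{2. Approximate solutions.}
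In Section~\ref{sec:approx} we start from $U_1\cdots U_N$. One cycle of corrections
modulates the solitons, inverts $\cH$ near each of them, and inverts $\Box$
globally. Each cycle gains $t^{-1/2}$. We then add the radiation, whose corrections
are supported away from the solitons. The result is a map $\Psi_a$ with
$\cN(\Psi_a)=O(t^{-\infty})$.

\smallskip\noindent\emph{3. Exact solutions.}
In Section~\ref{sec:exact} we show that the linearized flow at $\Psi_a$ loses only
a fixed power of $t$. The rapid decay of the error compensates for this loss, and
we solve $\cN(\Psi_ae^\eta)=0$ backward from infinity.

\section{Nondegeneracy of the Skyrmion}\label{sec:static}
This section proves Proposition~\ref{prop:nondeg}. The following notation is used
only here. A dot stands for $r\rd_r$, and
\begin{gather*}
 s=\sin Q,\quad c=\cos Q,\quad u=\frac{s^2}{r^2},\quad g=(Q')^2,\quad
 k=\frac{rQ'}s=\sqrt{g/u},\\
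 a=(1+2u)g,\quad b=(g-u)(1+u),\quad h=1+u-g,\quad T=a-2u-u^2.
\end{gather*}
Up to a factor, $T$ is the radial stress. We need the following results of McLeod
and Troy, in the form recalled in \cite[Lemma~2.1]{Jeong26}.

\begin{lem}[The profile, \cite{MT91}]\label{lem:MT}
We have $Q'>0$ and $T>0$ for $r>0$. There are $\alpha,\beta>0$ such that
$Q=\alpha r+O(r^3)$ as $r\to0$, while $r^2(\pi-Q)\to\beta$ and $r^3Q'\to2\beta$ as
$r\to\infty$.
\end{lem}

The map $U$ is smooth at the origin, by elliptic regularity for the transformed
equation in \cite[Lemma~3.2]{Jeong26}. Differentiating \eqref{eq:ode} then gives
$U-1\in S^2(\R^3)$, so $\Xi_i\in S^2(\R^3)$. Equation \eqref{eq:ode} also yields
\begin{equation}\label{eq:flow}
\begin{gathered}
 \dot u=-2u(1-kc),\qquad \dot c=-ks^2,\qquad \dot T=-4b,\\
 (1+2u)\dot k=-k+c(2-k^2)+2u\big(k+c(1-2k^2)\big).
\end{gathered}
\end{equation}

\subsection{Bounds on the stress}
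\begin{lem}\label{lem:profile}
For $r>0$ the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $k>1$ and $kc<1$. In particular $b>0$, $h<1$, and $u$ is decreasing.
\item $T\ge u/2$ wherever $u\le1/3$.
\item $q\coloneqq T/(u(1+u))\le14/5$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $T(0)=\alpha^4-\alpha^2\ge0$, we have $\alpha\ge1$. Taylor expansion in
\eqref{eq:ode} gives
\[
 k=1+\frac{2\alpha^2-1}{10(1+2\alpha^2)}\alpha^2r^2+O(r^4),\qquad
 c=1-\tfrac12\alpha^2r^2+O(r^4).
\]
So both inequalities hold for small $r>0$. If $k=1$ at some $r>0$, then
$T=u(u-1)>0$ there, and $(1+2u)\dot k=(1-c)(2u-1)>0$. If $kc=1$, then
$(1+2u)c\dot k=-2(1+u)s^2<0$ and $k\dot c<0$. Neither can happen at a first point of
failure.

(ii) By \eqref{eq:flow} and (i), $f=T/u$ satisfies
\[
 \dot f=2f(1-kc)-4(k^2-1)(1+u)\le2(k+1)\big(f-2(k-1)\big).
\]
If $f=1/2$ and $u\le1/3$, then $k^2=(5/2+u)/(1+2u)\ge17/10$, and so $\dot f<0$. Thus
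$f$ cannot cross $1/2$ upward on the half-line $\{u\le1/3\}$. Since $f\to2$ at
infinity, (ii) follows.

(iii) The limits of $q$ at $0$ and $\infty$ are $(\alpha^2-1)/(\alpha^2+1)$ and $2$.
Suppose that $q$ has an interior maximum larger than $14/5$. Put $d=1-kc>0$ and
$m=(1+u)/(1+2u)\in(\frac12,1)$. Then
\[
 k^2=(q+3)m-1,\qquad \dot m=2d(1-m)(2m-1),\qquad \dot q=\frac{2q}m\Phi,
\]
where $\Phi=d-2m(k^2-1)/q$. At the maximum, $\Phi=0$ and $\dot\Phi\le0$. There we
have $2k\dot k=(q+3)\dot m>0$, and
\begin{equation}\label{eq:Phi}
 \frac9{28}\le d=2m^2+\frac{2m(3m-2)}q\le\frac{19}7m^2,\qquad
 \frac{\dot\Phi}{k^2}=1-c^2-\frac{c\dot k}{k^2}-\frac4q\dot m.
\end{equation}
For the lower bound on $d$ we used $2m(k^2-1)\ge(q-1)/2$. We show that $\dot\Phi>0$,
which is a contradiction.

Suppose that $c>0$. Then $d<1$, $kc\le19/28$ and $k^2\ge19/10$. Hence $c^2\le1/4$
and $\dot m\le1/4$. Since $q+3\le2(k^2+1)\le2k^4$, we also have
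$c\dot k/k^2\le\dot m$. Therefore
$\dot\Phi/k^2\ge\frac34-\frac14(1+\frac{10}7)>0$.

Suppose that $c\le0$, and put $n=2m-1$. On $[\frac12,1]$ we have
$\frac{19}7m^2-1\le\frac{12}7mn$ and $\frac{29}5m-1\ge\frac{24}5m^2$. Thus
\[
 c^2=\frac{(d-1)^2}{k^2}\le\frac{30}{49}n^2\le\frac58n^2,\qquad
 \frac4q\dot m\le\frac{380}{49}m^2(1-m)n\le n(1+n)^2(1-n).
\]
By \eqref{eq:Phi},
\[
 \frac{\dot\Phi}{k^2}\ge1-\frac58n^2-n(1+n)^2(1-n)
 =\Big(n^2+\frac n2-1\Big)^2+\frac{n^2}8>0.\qedhere
\]
\end{proof}

\subsection{The second variation}
Away from the origin, write maps near $U$ as $-\cos\theta-\nu\sin\theta$ with
$\nu\in\bS^2$. The variation $Ue^{\eps\eta}$ corresponds to $\delta\theta=Q'\rho$ and
$\delta\nu=z$, where $\rho(r,\omega)$ is a scalar and $z(r,\cdot)$ is a vector field
on $\bS^2$. In the next lemma $\nabla$ acts on the unit sphere, and
$|\mathring\nabla z|^2=(\nabla_1z_1-\nabla_2z_2)^2+(\nabla_1z_2+\nabla_2z_1)^2$. Set
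\[
 D=\operatorname{div}z,\qquad\xi_1=\rho_r,\qquad\xi_2=D+\frac{2\rho}r,\qquad
 \xi_3=rz_r+\frac{\nabla\rho}r.
\]

\begin{lem}\label{lem:hess}
For $\eta\in C_c^\infty(\R^3\setminus\{0\})$,
\begin{equation}\label{eq:hess}
\begin{aligned}
 \jp{\cH\eta,\eta}=\int_0^\infty\!\!\int_{\bS^2}
 \Big\{r^2\big[&a\xi_1^2-2uh\xi_1\xi_2+u^2\xi_2^2+u(1+u)|\xi_3|^2\\
 &+u(1+g)|\mathring\nabla z|^2\big]+b(|\nabla\rho|^2-2\rho^2)\Big\}\,d\omega\,dr.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Let $\Sigma=\sin^2\theta$, and let $\mathcal J$ be the Jacobian of $\nu(r,\cdot)$.
With respect to $d\omega\,dr$, the density of $2E$ is
\begin{align*}
 &r^2\theta_r^2+|\nabla\theta|^2+\Sigma(r^2|\nu_r|^2+|\nabla\nu|^2)
 +\Sigma|\theta_r\nabla\nu-\nabla\theta\otimes\nu_r|^2\\
 &\qquad+r^{-2}\Sigma|\nabla\theta\wedge\nabla\nu|^2
 +\Sigma^2|\nu_r\times\nabla\nu|^2+r^{-2}\Sigma^2\mathcal J^2.
\end{align*}
As $U$ is critical, we may use the curve $\theta=Q+\eps\varphi$,
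$\nu=\exp_\omega(\eps z)$, with $\varphi=Q'\rho$. Then
$|\nabla\nu|^2=2\mathcal J+\eps^2|\mathring\nabla z|^2+O(\eps^3)$. Also
$\mathcal J=1+\eps D+O(\eps^2)$, and $\mathcal J$ has mean exactly one. Apart from
terms of mean zero and radial multiples of $\varphi^2$ and $\varphi\varphi_r$, the
coefficient of $\eps^2$ is
\begin{align*}
 &(r^2+2s^2)\varphi_r^2+(1+u)|\nabla\varphi|^2+r^4u(1+u)|z_r|^2
 +s^2(1+g)|\mathring\nabla z|^2+r^2u^2D^2\\
 &\qquad-2s^2Q'\nabla\varphi\cdot z_r+4s^2Q'\varphi_rD+4sc(1+g+2u)\varphi D.
\end{align*}
Subtract this from the integrand in \eqref{eq:hess}. The squares of derivatives
cancel. With $\mu=s^2(1+u+g)$, the terms that contain $z$ sum to
\[
 2\mu\nabla\rho\cdot z_r-2\mu\rho_rD-2\mu'\rho D,
\]
whose integral is that of $-2\rd_r(\mu\rho D)$, namely zero. So the two sides of
\eqref{eq:hess} differ by $\iint W(r)\rho^2$ for some function $W$.

Now polarize, and insert the translation mode
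$(\rho,z)=(\omega_1,\nabla\omega_1/r)$ in one argument. This mode lies in the kernel
of $\cH$. It also annihilates the right-hand side of \eqref{eq:hess}, because
$\xi_1,\xi_2,\xi_3,\mathring\nabla z$ and $(\Delta_{\bS^2}+2)\rho$ all vanish. Hence
$W=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
Let $Y$ run through an orthonormal basis of spherical harmonics, with eigenvalues
$L=l(l+1)$. The form \eqref{eq:hess} is diagonal in the modes $\rho(r)Y$,
$z=z_1(r)\nabla Y+z_2(r)\nabla^\perp Y$, and
$\int|\mathring\nabla z|^2=L(L-2)(z_1^2+z_2^2)$. The contribution of $z_2$ is
\[
 L\int_0^\infty u\big[(1+u)r^2(z_2')^2+(L-2)(1+g)z_2^2\big]r^2dr\ge0.
\]
From now on write $\xi_1=\rho'$, $\xi_2=2\rho/r-Lz_1$ and $\xi_3=rz_1'+\rho/r$. The
remaining contribution is $\int_0^\infty F\,r^2dr$, where
\begin{align*}
 F&=a\xi_1^2-2uh\xi_1\xi_2+u^2\xi_2^2+Lu(1+u)\xi_3^2+G,\\
 G&=(L-2)\big(Lu(1+g)z_1^2+b\rho^2/r^2\big).
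\end{align*}

\smallskip\noindent\underline{Step 1}: $l=0$.
Here $\dot\xi_2=2\xi_1-\xi_2$. Subtracting the total derivative
$\frac14r^{-2}(r^3T\xi_2^2)'$ turns $F$ into
\[
 a\xi_1^2-(g+u^2)\xi_1\xi_2+\tfrac14(g+3u^2)\xi_2^2.
\]
This form is positive definite, because $g>u$ gives
\[
 a(g+3u^2)-(g+u^2)^2=2ug^2+gu^2+6gu^3-u^4>0.
\]

\smallskip\noindent\underline{Step 2}: $l=1$.
Here $G=0$ and $\dot\xi_2=2(\xi_1-\xi_3)$. Subtracting $\frac18r^{-2}(r^3T\xi_2^2)'$
turns $F$ into
\[
 a\xi_1^2-2\Big(uh+\frac T4\Big)\xi_1\xi_2+\Big(u^2+\frac{4b-3T}8\Big)\xi_2^2
 +\frac T2\xi_2\xi_3+2u(1+u)\xi_3^2.
\]
Put $w=u/(1+u)$, $p=1+q/4$ and $\kappa=(1+w)k^2=q+2-w$. The minimum over
$\xi_1,\xi_3$ equals $u(1+u)R\,\xi_2^2$, where
\begin{align*}
 R&=w+\frac{k^2-1}2-\frac{3q}8-\frac{(p-wk^2)^2}\kappa-\frac{q^2}{32}\\
 &=\frac{q(8-q^2)}{32(q+2)}
 +w\Big[1+\frac1{2(1+w)}-\frac{p^2}{(q+2)\kappa}-\frac{w\kappa}{(1+w)^2}\Big].
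\end{align*}
Since $0<q\le14/5$, the first term is positive, $p^2/(q+2)\le2/3$, and
$1\le\kappa\le5-w$. The convex function $\frac2{3\kappa}+\frac{w\kappa}{(1+w)^2}$ is
at most $\frac23+\frac14$ at $\kappa=1$. At $\kappa=5-w$ it is at most
$\frac16+\frac{25}{24}$, because $25(1+w)^2-24w(5-w)=(7w-5)^2$. Both values are less
than $5/4$, so $R>0$ and the form is positive definite.

\smallskip\noindent\underline{Step 3}: $l\ge2$.
The Cauchy--Schwarz inequality gives $\xi_2^2\le(\frac1b+\frac3{2u})G$. Minimizing
over $\xi_1$, we obtain $F\ge\frac2{15}G$ provided that
\begin{equation}\label{eq:l2}
 \frac{u^2(h^2-a)}a\Big(\frac1b+\frac3{2u}\Big)\le\frac{13}{15}.
\end{equation}
If $h\le0$, then $q\le3$ gives $g\le2u+\frac32$. Hence
$|h|\le\min(g,u+\frac12)$ and $h^2<a$.

If $h>0$, then $T>0$ gives $a>2u+u^2$ and $h<1-\frac{u(1-u)}{1+2u}$, and we recall
that $h<1$. For $u\ge\frac12$ this yields $h^2<1<a$. For
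$\frac13\le u\le\frac12$ it yields $h^2<\frac{49}{64}<\frac79<a$. For $u<\frac13$,
Lemma~\ref{lem:profile}(ii) gives
\[
 a\ge\frac52u,\qquad h^2-a\le1-2u,\qquad
 \frac bu\ge\frac{(\frac32-u)(1+u)}{1+2u}\ge\frac32(1-2u).
\]
The left-hand side of \eqref{eq:l2} is then at most
$\frac25(\frac23+\frac32)=\frac{13}{15}$.

\smallskip\noindent\underline{Step 4}: Kernel and coercivity.
The space $C_c^\infty(\R^3\setminus\{0\})$ is dense in $\dot H^1$. By Fatou's lemma,
the nonnegative lower bounds above extend to $\dot H^1$. A null vector therefore has
only $l=1$ components, in which $\rho$ and $z_2$ are constant and $z_1=\rho/r$. These
are the translations and rotations.

Finally, at $U$,
\begin{align*}
 C^{ik}\rd_k\eta\cdot\rd_i\eta=|\nabla\eta|^2
 &+\tfrac12\sum_{i,k}|\rd_i\eta\times A_k+A_i\times\rd_k\eta|^2\\
 &+\sum_{i,k}(A_i\times A_k)\cdot(\rd_i\eta\times\rd_k\eta).
\end{align*}
After an integration by parts, the last sum is bilinear in $(\eta,\nabla\eta)$ with
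coefficients $O(\jp y^{-3})$. The same is true of $\eta\cdot[J^i,\rd_i\eta]$. Such
terms are weakly continuous on $\dot H^1$. If coercivity failed, a normalized
sequence orthogonal to all $Z_i$ with $\jp{\cH\eta_n,\eta_n}\to0$ would thus have a
nonzero weak limit point in the kernel. This is impossible.
\end{proof}

\section{Approximate solutions}\label{sec:approx}
In this section functions need only be defined for large $t$. Let
$\tau=(t^2+|x|^2)^{1/2}$. Choose $\delta>0$ so small that, for large $t$, the cones
$\cC_j=\{|y_j|\le4\delta s_j\}$ are disjoint and lie in $\{|x|<(1-\delta)t\}$. Let
$\chi_j=\chi(|y_j|/(\delta s_j))$ on $\cC_j$, and $\chi_j=0$ elsewhere. The
\emph{outer region} is the complement of $\bigcup_j\{|y_j|<\delta s_j\}$.

We write $f\in S^{p,q}$ if, for all $a$ and $\beta$,
\begin{align*}
 |\rd_{s_j}^a\rd_{y_j}^\beta f|&\les\tau^{-p-a}\jp{y_j}^{-q-|\beta|}
 &&\text{on each }\cC_j,\\
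 |\rd^\beta f|&\les\tau^{-p-q-|\beta|}&&\text{in the outer region}.
\end{align*}
Indices add under multiplication, $\rd S^{p,q}\subset S^{p,q+1}$, and
$S^{p,q}\subset S^{p',q'}$ when $p\ge p'$ and $p+q\ge p'+q'$. The corrections will
belong to
\[
 \cZ^p=\{\eta\in S^{p-1/2,0}:\ \rd\eta\in S^{p,1/2}\}.
\]
We call $\Psi$ \emph{admissible} if
\[
 \Psi=W_1\cdots W_Ne^\zeta,\qquad W_j=U^{\chi_j\sigma_j(s_j)}(y_j),\qquad
 \sigma_j\in S^1(\R),\quad\zeta\in\cZ^3.
\]
Then $A\in S^{0,3}$. On $\cC_j$ we have $\Psi=gW_jh$, where $g-1,h-1\in S^{2,0}$, and
where $\ell=g^{-1}dg$ and $m=dh\,h^{-1}$ lie in $S^{3,0}$. With
$A_{(j)}=U_j^{-1}dU_j$, it follows that
\begin{equation}\label{eq:Aj}
 A-A_{(j)}\in S^{1,2}\quad\text{on }\cC_j.
\end{equation}
Moreover, \eqref{eq:gauge} gives, on $\cC_j$,
\begin{equation}\label{eq:local}
 h\,\cN(\Psi)h^{-1}=\rd_\alpha J^\alpha(B)+[J^\alpha(B),m_\alpha],\quad
 B=W_j^{-1}dW_j+W_j^{-1}\ell W_j+m.
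\end{equation}

\subsection{Two model problems}
\begin{lem}[Elliptic problem]\label{lem:ell}
There is a continuous linear map $\mathcal G$ from
$\{f\in S^{3/2}(\R^3):\jp{f,\Xi_i}=0\text{ for all }i\}$ to $S^{-1/2}(\R^3)$ such
that $\cH\mathcal Gf=f$.
\end{lem}

\begin{proof}
Set $\eta_1(y)=\frac1{4\pi}\int(|y-y'|^{-1}-\jp{y'}^{-1})f(y')dy'$. Then
$-\Delta\eta_1=f$ and $|\eta_1|\les\jp y^{1/2}$. Rescaled interior estimates give
$\eta_1\in S^{-1/2}$, and so $f_1=f-\cH\eta_1\in S^{7/2}\subset L^{6/5}$. We have
$\jp{\cH\eta_1,\Xi_i}=0$, since the boundary terms on $|y|=R$ are $O(R^{-1/2})$.
Thus $\jp{f_1,\Xi_i}=0$. By Proposition~\ref{prop:nondeg} and the Lax--Milgram
lemma, there is a unique $\eta_2\in\dot H^1$ orthogonal to all $Z_i$ with
$\cH\eta_2=f_1$. The operator $\cH$ is strongly elliptic by \eqref{eq:symbol} below,
and $\eta_2\in L^6$. Rescaled interior estimates therefore give $\eta_2\in S^{1/2}$.
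Put $\mathcal Gf=\eta_1+\eta_2$.
\end{proof}

\begin{lem}[Wave problem]\label{lem:wave}
Let $p\ge3$ and $f\in S^{p+1,1/2}$. Then
\[
 \eta(t,x)=\int_{\R^3}\frac{f(t+|z|,x+z)}{4\pi|z|}\,dz
\]
satisfies $\Box\eta=-f$, $\eta\in S^{p-1/2,0}$ and $\rd\eta\in S^{p+1/2,0}$. In
particular $\eta\in\cZ^p$.
\end{lem}

\begin{proof}
This is the advanced potential, and $\tau(t+|z|,x+z)\sim\tau(t,x)+|z|$. For the
source $(1-\sum\chi_j)f$, differentiation under the integral gives
$|\rd^\beta\eta|\les\tau^{-p+1/2-|\beta|}$.

For the source $f_j=\chi_jf$, use the coordinates $(s,y)=(s_j,y_j)$. The advanced
fundamental solution is Lorentz invariant, so
\[
 \eta(s,y)=\int\frac{f_j(s+|y-y'|,y')}{4\pi|y-y'|}\,dy'.
\]
Split the integral with $\chi(4|y-y'|/\jp y)$. In the near part take $y'-y$ as the
variable of integration. Then $\rd_s^a\rd_y^\beta$ of this part is
$O(\tau^{-p-1-a}\jp y^{3/2-|\beta|})$.

In the far part keep $y'$ as the variable. Consider a dyadic shell
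$|y-y'|\sim R\gtrsim\jp y$. Each $\rd_y$ costs $R^{-1}$ there, and the integral of
$\jp{y'}^{-1/2}$ over the shell is $O(R^{5/2})$. So the same derivative of the far
part is bounded by
\[
 \sum_{R\gtrsim\jp y}(\tau+R)^{-p-1-a}R^{3/2-|\beta|}\les
 \begin{cases}\tau^{-p+1/2-a-|\beta|},&|\beta|\le1,\\
 \tau^{-p-1-a}\jp y^{3/2-|\beta|},&|\beta|\ge2.\end{cases}
\]
We have $\jp y\les\tau$ everywhere, and $\jp y\sim\tau$ outside $\{|y|<\delta s\}$.
The asserted bounds follow.
\end{proof}

\subsection{Improving the error}
\begin{lem}[Multiplication]\label{lem:mult}
Let $p\ge3$ and $\eta\in\cZ^p$. Let $\Psi$ be admissible, with
$\cN(\Psi)\in S^{p,3/2}$. Then $\Psi e^\eta$ is admissible, $\zeta$ changes by an
element of $\cZ^p$, and
\[
 \cN(\Psi e^\eta)-\cN(\Psi)-P_\Psi\eta\in S^{p+2,3/2}.
\]
\end{lem}

\begin{proof}
We have $\log(e^\zeta e^\eta)-\zeta=\Gamma(\zeta,\eta)\eta$ with $\Gamma$ smooth near
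zero, which gives the first two claims. In \eqref{eq:gauge} with $h=e^\eta$, we have
$m\in S^{p,1/2}$ and $m-d\eta\in S^{2p-1/2,1/2}$. The nonlinear terms thus lie in
$S^{2p-1/2,3/2}+S^{2p,1}\subset S^{p+2,3/2}$. The other terms lie in $S^{p,3/2}$, so
conjugation by $e^\eta$ changes them by an element of $S^{p+2,3/2}$.
\end{proof}

\begin{lem}[Modulation]\label{lem:mod}
Let $\Psi$ be admissible, $p\ge2$, and $\lambda\in S^{p-2}(\R;\R^6)$. Define
$\Psi_\eps$ by replacing $\sigma_j$ with $\sigma_j+\eps\lambda$. Then
\[
 \rd_\eps\cN(\Psi_\eps)|_{\eps=0}
 +\chi_j\sum_i\lambda_i''(s_j)(M\Xi_i)(y_j)\in S^{p+1,1},
\]
uniformly when $\sigma_1,\dots,\sigma_N,\zeta$ range over bounded sets.
\end{lem}

\begin{proof}
Let $\xi=\Psi^{-1}\rd_\eps\Psi_\eps|_{\eps=0}$. It lies in $S^{p-2,2}$ and is
supported in $\operatorname{supp}\chi_j$. By \eqref{eq:gauge},
\begin{equation}\label{eq:dN}
 \rd_\eps\cN(\Psi_\eps)|_{\eps=0}=P_\Psi\xi+[\cN(\Psi),\xi]\in S^{p-2,4}.
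\end{equation}
This settles the outer region.

Where $\chi_j=1$, drop the index $j$, so that $W=U^{\sigma(s)}(y)$. The right-hand
side of \eqref{eq:local} is $\cN(W)$ plus a polynomial in $W^{\pm1}$, $\ell$, $m$ and
their derivatives. Each monomial contains one of
$\ell,m,\rd\ell,\rd m\in S^{3,0}$. These do not depend on $\eps$, and
$\rd_\eps W\in S^{p-2,2}$. So the $\eps$-derivative of the polynomial lies in
$S^{p+1,2}$.

Next, $J^0$ is linear in $A_0$, while $J^i$ is the static current plus a term
quadratic in $A_0$. Since $U^\sigma$ is a static solution for each fixed $\sigma$,
\[
 \cN(W)=-\sum_i\sigma_i''\,\Gamma_i(\sigma,y)
 +\sum_{i,k}\sigma_i'\sigma_k'\,\Gamma_{ik}(\sigma,y).
\]
Here $\Gamma_i,\Gamma_{ik}$ are smooth in $\sigma$ with values in $S^2(\R^3)$, and
$\Gamma_i(0,\cdot)=M\Xi_i$. Differentiate in $\eps$. The products $\sigma\lambda''$,
$\sigma''\lambda$, $\sigma'\lambda'$ and $(\sigma')^2\lambda$ all lie in
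$S^{p+1}(\R)$. Conjugation by $h\in1+S^{2,0}$ does not affect the conclusion.
\end{proof}

\begin{prop}[Approximate multi-soliton]\label{prop:sol}
There is an admissible $\Psi_\infty$ such that $\cN(\Psi_\infty)\in S^{p,0}$ for
every $p$.
\end{prop}

\begin{proof}
\underline{Step 1}: The product.
Let $\Psi=U_1\cdots U_N$. Since $U_k$ solves \eqref{eq:skyrme}, the divergence of
$A_{(k)}$ is a symbol of size $\tau^{-10}$ outside $\{|y_k|<\delta s_k\}$. The form
$A$ is a sum of conjugates of the $A_{(k)}$, so $\cN(\Psi)$ is a symbol of size
$\tau^{-6}$ in the outer region. For the same reason,
$\rd^\alpha\ell_\alpha,\rd^\alpha m_\alpha\in S^{6,0}$ on $\cC_j$. After using
$\cN(U_j)=0$, every other term of \eqref{eq:local} has one factor in $S^{3,0}$ and one
in $S^{0,3}$. Hence $\cN(\Psi)\in S^{3,3}\subset S^{3,3/2}$.

\smallskip\noindent\underline{Step 2}: Correction near the solitons.
Suppose that $\Psi$ is admissible and $f=\cN(\Psi)\in S^{p,3/2}$ for some $p\ge3$.
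The matrix $\jp{M\Xi_i,\Xi_k}$ is finite and positive definite. We can therefore
choose $\lambda_j''\in S^p(\R;\R^6)$ such that, for each fixed $s_j$, the function
\[
 f_j=\chi_jf-\sum_i\lambda_{j,i}''(s_j)M\Xi_i
\]
of $y_j$ is orthogonal to all $\Xi_k$. Integrating twice from infinity gives
$\lambda_j\in S^{p-2}(\R)\subset S^1(\R)$. Let $\Psi'$ be the admissible map with
parameters $\sigma_j+\lambda_j$. Lemma~\ref{lem:mod}, integrated in $\eps$, gives
\[
 \cN(\Psi')-\sum_j\chi_jf_j\in S^{p+1,1/2}.
\]
Here we used that $S^{p,3/2}$ and $S^{p+1,1/2}$ impose the same bounds in the outer
region. Put
\[
 \eta=\sum_j\chi_j\,\mathcal Gf_j\in S^{p,-1/2}\subset\cZ^p.
\]
On $\cC_j$ we have $\rd_{s_j}^2\eta\in S^{p+2,-1/2}$. By \eqref{eq:P} and
\eqref{eq:Aj}, also $(P_{\Psi'}-P_{U_j})\eta\in S^{p+1,5/2}$. So \eqref{eq:PU} gives
$P_{\Psi'}\eta+\sum\chi_jf_j\in S^{p+1,1/2}$. By Lemma~\ref{lem:mult}, the map
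$\Psi''=\Psi'e^\eta$ satisfies $\cN(\Psi'')\in S^{p+1,1/2}$.

\smallskip\noindent\underline{Step 3}: Correction between the solitons.
Apply Lemma~\ref{lem:wave} to $\cN(\Psi'')$, and call the result $\tilde\eta$. The
operator \eqref{eq:P} involves only derivatives of $\tilde\eta$, and $A\in S^{0,3}$.
Hence $(P_{\Psi''}-\Box)\tilde\eta\in S^{p+1/2,3}$. Lemma~\ref{lem:mult} now gives
\[
 \cN(\Psi''e^{\tilde\eta})\in S^{p+1/2,3/2}.
\]

\smallskip\noindent\underline{Step 4}: Summation.
Iteration produces admissible maps $\Psi^{(n)}$ with
$\cN(\Psi^{(n)})\in S^{p_n,3/2}$, where $p_n=3+n/2$. The $n$-th increments of
$\sigma_j$ and $\zeta$ lie in $S^{p_n-2}(\R)$ and $\cZ^{p_n}$. As in Borel's lemma,
multiply them by $1-\chi(s_j/R_n)$ and $1-\chi(\tau/R_n)$ respectively, with
$R_n\to\infty$ fast enough, and sum. We obtain parameters with
$\sigma_j-\sigma_j^{(n)}\in S^{p_n-2}(\R)$ and $\zeta-\zeta^{(n)}\in\cZ^{p_n}$ for all
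$n$. The corresponding map satisfies
$\cN(\Psi_\infty)-\cN(\Psi^{(n)})\in S^{p_n-2,0}$ for all $n$.
\end{proof}

\subsection{Radiation}
By the strong Huygens principle, $\phi$ is supported in $\{||x|-t|\le R\}$ for some
$R$, and $|\rd^\beta\phi|\les t^{-1}$. Let $\Omega=\{|x|\ge t-R\}$. For large $t$
this set is disjoint from the cones $\cC_j$.

\begin{prop}[Approximate solution]\label{prop:app}
There is a smooth map $\Psi_a$, equal to $\Psi_\infty$ outside $\Omega$, that
satisfies \eqref{eq:decomp}--\eqref{eq:rate}. For all $\beta$ and $K$,
\begin{equation}\label{eq:app}
 \|\rd^\beta\cN(\Psi_a)(t)\|_2\les_Kt^{-K},\qquad
 \Big|\rd^\beta\Big(\Psi_a^{-1}d\Psi_a-\sum_jA_{(j)}\Big)\Big|\les t^{-1}.
\end{equation}
\end{prop}

\begin{proof}
For small $w$ we have $e^{-w}de^w=\Gamma(w)dw$, where
$\Gamma(w)=I-\frac12[w,\cdot]+O(|w|^2)$. Since $[\rd^\alpha w,\rd_\alpha w]=0$,
\[
 \cN(e^w)=\Gamma(w)\big(\Box w+\cK(w)\big),
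\]
where $\cK$ is a smooth function of $(w,\rd w,\rd^2w)$ that vanishes to third order
at zero.

On $\{|x|>(1-\delta)t\}$, write $\Psi_\infty=e^{w_{-1}}$, so that
$|\rd^\beta w_{-1}|\les\tau^{-2-|\beta|}$. Set $\phi_0=\phi$, and for $n\ge0$ define
\[
 w_n=w_{n-1}+\phi_n,\qquad\Box\phi_{n+1}=\cK(w_{n-1})-\cK(w_n),
\]
using Duhamel's formula from $t=\infty$. We claim that $\phi_n$ is supported in
$\Omega$, and that $\|\rd^\beta\phi_n\|_6\les t^{-(n+2)/3}$ for all $\beta$.

This holds for $n=0$. Assume it up to $n$. Then all derivatives of $w_{n-1}$ and
$w_n$ are $O(t^{-2/3})$ in $L^6\cap L^\infty$ on $\Omega$. By H\"older's inequality,
\[
 \|\rd^\beta(\cK(w_n)-\cK(w_{n-1}))\|_2\les t^{-(n+6)/3}.
\]
The energy inequality gives $\|\rd\rd^\beta\phi_{n+1}\|_2\les t^{-(n+3)/3}$, and
Sobolev's inequality gives the $L^6$ bound. The future of a point outside $\Omega$
does not meet $\Omega$, so the support property persists. This proves the claim.

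By telescoping,
\[
 \Box w_n+\cK(w_n)=\Box w_{-1}+\cK(w_{-1})+\cK(w_n)-\cK(w_{n-1}).
\]
Let $w=w_0+\sum_{n\ge1}(1-\chi(t/R_n))\phi_n$, with $R_n\to\infty$ fast enough, and
put $\Psi_a=e^w$ on $\Omega$. Together with Proposition~\ref{prop:sol}, the above
estimates give the first bound in \eqref{eq:app}. The second follows from
\eqref{eq:Aj} and $|\rd^\beta w|\les t^{-1}$.

It remains to check \eqref{eq:rate}. The function $\Psi_\infty-1-\sum(U_j-1)$ lies in
$S^{1,2}+S^{5/2,0}$, so it satisfies \eqref{eq:rate}. The function
$\Psi_a-\Psi_\infty-\phi$ equals $w-w_0$ plus terms at least quadratic in $w$ or
$w_{-1}$. It satisfies \eqref{eq:rate} by the bounds on $\phi_n$, $n\ge1$, and by
$|\rd^\beta w|\les t^{-1}$ and $\|\rd\rd^\beta w\|_{L^2(\Omega)}\les1$.
\end{proof}

\section{Exact solutions}\label{sec:exact}
From now on $A=\Psi_a^{-1}d\Psi_a$ and $P=P_{\Psi_a}$, and $t$ is large.

\subsection{A frame moving with the solitons}
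Define
\[
 V=\sum_j\chi_jv_j,\qquad X=\rd_t+V\cdot\nabla,\qquad\vartheta^i=dx^i-V^idt.
\]
Then $\sup|V|<1$, and $(dt,\vartheta^i)$ is dual to $(X,\rd_i)$. By \eqref{eq:app},
the functions $\rd V$ and $XA$ are $O(t^{-1})$ with all their derivatives.

For covectors, write $C(\xi,\xi')=C^{\alpha\beta}(A)\xi_\alpha\xi'_\beta$.
Differentiating $\mathcal L$ twice gives, for $e\in\R^3$,
\begin{equation}\label{eq:symbol}
 C(\xi,\xi)e\cdot e=\xi_\alpha\xi^\alpha
 \big(|e|^2+(e\times A_\beta)\cdot(e\times A^\beta)\big)
 -|e\times\xi^\alpha A_\alpha|^2.
\end{equation}
Suppose that $A_0=0$ in some inertial frame. Then \eqref{eq:symbol} is at most
$\xi_\alpha\xi^\alpha|e|^2$ for timelike $\xi$. By the Cauchy--Schwarz inequality, it
is at least $\xi_\alpha\xi^\alpha|e|^2$ when $\xi$ is purely spatial in that frame.
Now, where $\chi_j=1$, we have $A=A_{(j)}+O(t^{-1})$, and the $\vartheta^i$ are
purely spatial in the rest frame of $U_j$. In the outer region, $A=O(t^{-1})$.
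Consequently
\[
 \sM=-C(dt,dt),\qquad c^{ik}=C(\vartheta^i,\vartheta^k)
\]
satisfy, uniformly in $(t,x)$,
\begin{equation}\label{eq:hyp}
 \sM\gtrsim I,\qquad c^{ik}\xi_i\xi_k\gtrsim|\xi|^2I.
\end{equation}

Let $\mathsf j^0=\sum_jJ^0(A_{(j)})$ and
$\mathsf j^i=\sum_j\big(J^i(A_{(j)})-v_j^iJ^0(A_{(j)})\big)$. Each $U_j$ is a solution
that depends only on $x-v_jt$, so $\rd_i\mathsf j^i=0$. Thus, of the two spatial
operators
\begin{align*}
 \sH\psi&=-\rd_i(c^{ik}\rd_k\psi)-[\mathsf j^i,\rd_i\psi],\\
 \sB\psi&=C(dt,\vartheta^i)\rd_i\psi+\rd_i\big(C(\vartheta^i,dt)\psi\big)
 +[\mathsf j^0,\psi],
\end{align*}
the first is symmetric and the second is antisymmetric. Expanding \eqref{eq:P} in the
frame $(X,\rd_i)$ gives
\begin{equation}\label{eq:frame}
 P\eta=-\sM X^2\eta+\sB X\eta-\sH\eta+\sR(X\eta,\nabla\eta).
\end{equation}
Here $\sR$ is pointwise linear, and its coefficients are $O(t^{-1})$ with all their
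derivatives.

We have $\frac d{dt}\int F=\int(XF+F\operatorname{div}V)$, and also
$|\mathsf j|+t|X\mathsf j|\les\sum_j\jp{y_j}^{-3}$. Hardy's inequality about each
soliton therefore gives
\begin{equation}\label{eq:deriv}
\begin{aligned}
 \tfrac d{dt}\jp{\sM\pi,\pi}&=2\jp{\sM X\pi,\pi}+O(t^{-1}\|\pi\|_2^2),\\
 \tfrac d{dt}\jp{\sH\psi,\psi}&=2\jp{\sH\psi,X\psi}+O(t^{-1}\|\nabla\psi\|_2^2).
\end{aligned}
\end{equation}

\subsection{The linear estimate}
For $\mu=(j,i)$, let $Z_\mu=Z_i(y_j)$.

\begin{lem}[Coercivity]\label{lem:coer}
If $\jp{\psi,Z_\mu(t)}=0$ for all $\mu$, then
$\jp{\sH\psi,\psi}\sim\|\nabla\psi\|_2^2$.
\end{lem}

\begin{proof}
The upper bound follows from Hardy's inequality. For the lower bound, choose
logarithmic cutoffs with $\sum_{j=0}^N\varphi_j^2=1$ and
$|\nabla\varphi_j|\les(\log t)^{-1}\sum_k|y_k|^{-1}$. For $j\ge1$, we require
$\varphi_j=1$ on $|y_j|\le t^{1/4}$ and $\varphi_j=0$ on $|y_j|\ge t^{1/2}$. By
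Hardy's inequality,
\[
 \jp{\sH\psi,\psi}=\sum_j\jp{\sH(\varphi_j\psi),\varphi_j\psi}
 +o(1)\|\nabla\psi\|_2^2,
\]
and the same formula holds for the Dirichlet integral.

On the support of $\varphi_0$, the form equals
$\int(|\nabla\cdot|^2-|V^i\rd_i\cdot|^2)$ up to a relative error $o(1)$. On the
support of $\varphi_j$, $j\ge1$, we have $V=v_j$, and we may replace the coefficients
by those of $U_j$ with the same error. At fixed $t$, the map $x\mapsto y_j$ is an
affine isomorphism. Moreover, $\rd_i\psi\,\vartheta^i$ is the differential of $\psi$
regarded as a function of $y_j$ alone. By Lorentz invariance, the resulting form is a
constant positive multiple of the form of $\cH$ in the variable $y_j$. Since
$\varphi_jZ_{(j,i)}=Z_{(j,i)}$, Proposition~\ref{prop:nondeg} applies to
$\varphi_j\psi$. Summing over $j$ completes the proof.
\end{proof}

Let $\Theta_\mu=\Psi_\infty^{-1}\rd_\eps\Psi_\eps|_{\eps=0}$, where $\Psi_\eps$ is as
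in Lemma~\ref{lem:mod} with $\Psi=\Psi_\infty$, $p=2$, and $\lambda$ the $i$-th unit
vector. This function is supported in $\cC_j$, where $\Psi_a=\Psi_\infty$. Both
$\Theta_\mu-\chi_j\Xi_i(y_j)$ and $X\Theta_\mu$ lie in $S^{1,2}$, and
$X^2\Theta_\mu\in S^{2,2}$. Lemma~\ref{lem:mod} and \eqref{eq:dN} give
$P\Theta_\mu\in S^{3,1}$. Then \eqref{eq:frame} gives
$|\sH\Theta_\mu|\les t^{-1}\jp{y_j}^{-3}$. In particular,
\begin{equation}\label{eq:Theta}
 \|P\Theta_\mu\|_2\les t^{-5/2},\qquad
 \|X\Theta_\mu\|_2+\|\sH\Theta_\mu\|_{6/5}\les t^{-1}.
\end{equation}

\begin{prop}[Polynomial loss]\label{prop:lin}
There is $C_0$ with the following property. If $\eta\in C^2([t_0,S];H^2)$ has zero
Cauchy data at $t=S$, then
\[
 \|\rd\eta(t)\|_2\les t\int_t^S(t'/t)^{C_0}\|P\eta(t')\|_2\,dt'
 \qquad\text{for }t_0\le t\le S.
\]
\end{prop}

\begin{proof}
The matrix $\jp{\Theta_\mu,Z_\nu}$ converges to an invertible diagonal matrix. We can
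therefore write
\[
 \eta=\sum_\mu a_\mu(t)\Theta_\mu+\psi,\qquad\jp{\psi,Z_\nu}=0,
\]
and we put
\[
 \pi=X\eta-\sum a_\mu X\Theta_\mu=X\psi+\sum a_\mu'\Theta_\mu.
\]
We have $XZ_\nu=0$, and $V$ is constant on the support of $Z_\nu$. Differentiating the
orthogonality conditions gives $\jp{X\psi,Z_\nu}=0$, and hence $|a'|\les\|\pi\|_2$.
Since $X^2\eta=X\pi+\sum(a_\mu'X\Theta_\mu+a_\mu X^2\Theta_\mu)$, equation
\eqref{eq:frame} becomes
\[
 \sM X\pi-\sB\pi+\sH\psi
 =-P\eta+\sum\big(a_\mu P\Theta_\mu-a_\mu'\sM X\Theta_\mu\big)+\sR(\pi,\nabla\psi).
\]
By Lemma~\ref{lem:coer},
\[
 \sE\coloneqq\jp{\sM\pi,\pi}+\jp{\sH\psi,\psi}+t^{-2}|a|^2
 \sim\|\pi\|_2^2+\|\nabla\psi\|_2^2+t^{-2}|a|^2.
\]
Using \eqref{eq:deriv}, and then \eqref{eq:Theta} and the antisymmetry of $\sB$, we
find
\begin{align*}
 \sE'&=2\jp{\sM X\pi+\sH\psi,\pi}-2\sum a_\mu'\jp{\psi,\sH\Theta_\mu}+O(t^{-1}\sE)\\
 &=O\big(t^{-1}\sE+\|P\eta\|_2\sqrt\sE\big).
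\end{align*}
Since $\sE(S)=0$ and $\|\rd\eta\|_2\les t\sqrt\sE$, Gronwall's inequality concludes
the proof.
\end{proof}

\subsection{Proof of the main theorem}
We look for a solution $\Psi=\Psi_ae^\eta$. Write $de^\eta\,e^{-\eta}=D(\eta)d\eta$,
where $D(0)=I$, and multiply \eqref{eq:gauge} by $D(\eta)^T$. For small $\eta$,
equation \eqref{eq:skyrme} is then equivalent to
\begin{equation}\label{eq:eta}
 \widetilde P\eta\coloneqq P\eta+\gamma^{\alpha\beta}\rd_\alpha\rd_\beta\eta
 =-D(\eta)^T\cN(\Psi_a)+\mathcal Q,
\end{equation}
where
\[
 \gamma^{\alpha\beta}=D^TC^{\alpha\beta}(A+Dd\eta)D-C^{\alpha\beta}(A)
 =(\gamma^{\beta\alpha})^T.
\]
Both $\gamma$ and $\mathcal Q$ are smooth functions of $(t,x,\eta,\rd\eta)$, with
derivatives bounded uniformly in $(t,x)$. At $(\eta,\rd\eta)=0$ they vanish to first
and second order, respectively.

We use the local existence theorem of Hughes, Kato and Marsden
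\cite[Theorem~III]{HKM77}. It concerns systems
\[
 a^{00}\rd_t^2\eta=a^{ik}\rd_i\rd_k\eta+(a^{0i}+a^{i0})\rd_t\rd_i\eta+b
\]
on $\R^3$, whose coefficients are smooth functions of $(t,x,\eta,\rd\eta)$ with
bounded derivatives. The hypotheses are that $(a^{\alpha\beta})^T=a^{\beta\alpha}$,
that $a^{00}\gtrsim I$ and $a^{ik}\xi_i\xi_k\gtrsim|\xi|^2I$, and that
$b(t,\cdot,0,0)$ is bounded in $H^{k-1}$. The Cauchy problem is then locally
well-posed in $H^k\times H^{k-1}$ for $k\ge4$. As usual, the solution continues and
retains its higher regularity while the $H^4\times H^3$ norm stays bounded and the
hypotheses hold. By \eqref{eq:hyp}, equation \eqref{eq:eta} has this form for small
$(\eta,\rd\eta)$, on any compact time interval, in coordinates transported by the
flow of $X$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=\eta_S$ solve \eqref{eq:eta} backward, with zero data at $t=S$. Put
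\[
 N_k(t)=\sum_{|\beta|\le k}\|\rd^\beta\eta(t)\|_2
 \sim\sum_{i\le k}\|X^i\eta(t)\|_{H^{k-i}}.
\]
Fix $k\ge4$. We claim that for every sufficiently large $K$ there is $T_{k,K}$,
independent of $S$, such that $\eta$ exists on $[T_{k,K},S]$ and satisfies
\begin{equation}\label{eq:boot}
 N_k(t)\le t^{-K}.
\end{equation}
The time derivatives at $t=S$ are determined by \eqref{eq:eta}, so \eqref{eq:app}
gives $N_k(S)\les_KS^{-2K}$. By continuity, it suffices to assume \eqref{eq:boot} on
$[t_0,S]$, with $t_0\ge T_{k,K}$, and to improve it there. Below, constants depend on
$K$ only where this is indicated.

\smallskip\noindent\underline{Step 1}: Low derivatives.
Sobolev product estimates, \eqref{eq:app} and \eqref{eq:eta} give
\begin{equation}\label{eq:source}
 \sum_{|\beta|\le k-2}\|\rd^\beta P\eta\|_2\les_Kt^{-2K}.
\end{equation}
Let $K>C_0+3$. Proposition~\ref{prop:lin} and one integration in time yield
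\begin{equation}\label{eq:low}
 \|\eta\|_2+\|\rd\eta\|_2\les_Kt^{3-2K}.
\end{equation}

\smallskip\noindent\underline{Step 2}: Elliptic estimates.
Let $\omega=X^{k-1}\eta$. For $0\le i\le k-2$, apply \eqref{eq:frame} to $X^i\eta$.
The operator $\sH$ is uniformly strongly elliptic, and $[P,X^i]$ has order at most
$i+1$. With \eqref{eq:source}, this gives
\[
 \|X^i\eta\|_{H^{k-i}}\les\|X^{i+2}\eta\|_{H^{k-i-2}}
 +\|X^{i+1}\eta\|_{H^{k-i-1}}+N_{k-1}+C_Kt^{-2K}.
\]
Descending induction on $i$ gives $N_k\les\|\rd\omega\|_2+N_{k-1}+C_Kt^{-2K}$. On
the other hand, solving \eqref{eq:frame} repeatedly for the highest power of $X$
gives
\[
 N_{k-1}\les\|\eta\|_{H^{k-1}}+\|X\eta\|_{H^{k-2}}+C_Kt^{-2K}.
\]
Interpolation with \eqref{eq:low} shows that, for every $\eps>0$,
\begin{equation}\label{eq:ell}
 N_{k-1}\le\eps N_k+C_{\eps,K}t^{3-2K},\qquad
 N_k\les\|\rd\omega\|_2+C_Kt^{3-2K}.
\end{equation}

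\smallskip\noindent\underline{Step 3}: Top-order energy.
The commutator $[P,X^{k-1}]$ has order $k$, and its coefficients are $O(t^{-1})$.
Apply $X^{k-1}$ to \eqref{eq:eta}. Apart from $\gamma^{\alpha\beta}\rd_\alpha\rd_\beta\omega$,
the nonlinear terms contain at most $k$ derivatives on each factor, and they are
$O(N_k^2)$ in $L^2$ since $k\ge4$. Thus
\[
 \|\widetilde P\omega\|_2\les t^{-1}N_k+C_Kt^{-2K}.
\]
By \eqref{eq:boot}, $|\gamma|+|\rd\gamma|\les t^{-1}$. Define
$\widetilde\sM,\widetilde\sB,\widetilde\sH$ using $C+\gamma$ in place of $C$. Then
\eqref{eq:hyp} and \eqref{eq:deriv} remain valid, and so does \eqref{eq:frame} for
$\widetilde P$, with remainder coefficients $O(t^{-1})$. Hence
\[
 \widetilde\sE=\jp{\widetilde\sM X\omega,X\omega}+\jp{\widetilde\sH\omega,\omega}
 \quad\text{satisfies}\quad|\widetilde\sE'|\les t^{-1}N_k^2+C_Kt^{-3K}.
\]
G\aa rding's inequality gives $\|\rd\omega\|_2^2\les\widetilde\sE+CN_{k-1}^2$.
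Integrate from $S$, and use \eqref{eq:ell} with $\eps$ small. We obtain a constant
$C_1$, independent of $K$ and $S$, such that
\[
 N_k(t)^2\le C_1\int_t^S\frac{N_k(t')^2}{t'}dt'+C_K(t^{1-3K}+t^{6-4K}).
\]
By \eqref{eq:boot}, the first term is at most $\frac{C_1}{2K}t^{-2K}$. Take
$K\ge2C_1$, and then $T_{k,K}$ large. This gives $N_k^2\le\frac12t^{-2K}$ and proves
the claim.

\smallskip\noindent\underline{Step 4}: Passage to the limit.
Fix an allowed $K$ for $k=4$, and let $T=T_{4,K}$. Every $\eta_S$ exists on $[T,S]$.
For each higher $k$, the claim gives bounds uniform in $S$ at large times.
Persistence of regularity extends them over the remaining compact interval down to
$T$. By the Arzel\`a--Ascoli theorem, some sequence $\eta_{S_n}$ with $S_n\to\infty$
converges locally with all derivatives. The limit $\eta$ solves \eqref{eq:eta} on
$[T,\infty)\times\R^3$. By Fatou's lemma, $\|\rd^\beta\eta(t)\|_2\les_Kt^{-K}$ for
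all $\beta$ and $K$.

Therefore $\Psi=\Psi_ae^\eta$ is a smooth solution of \eqref{eq:skyrme}. It inherits
\eqref{eq:decomp} and \eqref{eq:rate} from Proposition~\ref{prop:app}.
\end{proof}

\end{document}
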